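\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\BB}{\mathbb B}
\newcommand{\Bes}{\mathrm B}
\newcommand{\T}{\mathrm T}
\newcommand{\M}{\mathcal M}
\newcommand{\Sch}{\mathscr S}
\newcommand{\bs}{\mathsf b}
\newcommand{\eps}{\varepsilon}

\title[Canceling boundary conditions]{Canceling boundary conditions and
endpoint Sobolev inequalities on domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gmeineder and Rai\c t\u a characterized the operators $\A$ of order $k$ for
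which $\|\A u\|_{L^1}+\|u\|_{L^1}$ controls $\|D^{k-1}u\|_{L^{n/(n-1)}}$ on a
ball, when no boundary condition is imposed. We give the characterization for
boundary value problems with variable coefficients on smooth domains. It
consists of ellipticity, cancellation, the Lopatinski\u\i--Shapiro condition,
and a new cancellation condition at the boundary. The same conditions give the
endpoint Besov and Lorentz estimates. This answers a question of Van
Schaftingen. The new condition does not follow from the other three, so the
conjecture that those three suffice is false.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Previous results}
Let $n\ge2$ and $n'=n/(n-1)$. Let $\A$ be a homogeneous differential operator
of order $k\ge1$ with constant coefficients, from $V$ to $W$. Building on work
of Bourgain and Brezis \cite{BB}, Van Schaftingen \cite[Theorem 1.3]{VS13}
proved that
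\begin{equation}\label{eq:VS}
 \|D^{k-1}u\|_{L^{n'}(\R^n)}\le C\|\A u\|_{L^1(\R^n)},
 \qquad u\in C_c^\infty(\R^n;V),
\end{equation}
holds if and only if $\A$ is elliptic and canceling (conditions (E) and (C)
below). Stolyarov \cite{St1} improved the left side to the Lorentz and Besov
norms with fine index $1$; see also \cite{St3}. Local estimates for variable
coefficients are due to Hounie and Picon \cite{HP}. The endpoint estimates for
Hodge systems on closed manifolds are due to Goodman, Hern\'andez and Spector
\cite{GHS}.

Up to the boundary, the best results known to us are the following.
\begin{itemize}
\item Gmeineder and Rai\c t\u a \cite{GR} proved that on a ball $\Omega$ the
inequality
\begin{equation}\label{eq:GR}
 \|u\|_{W^{k-1,n'}(\Omega)}\le C\big(\|\A u\|_{L^1(\Omega)}+\|u\|_{L^1(\Omega)}\big)
\end{equation}
holds for all $u\in C^\infty(\overline\Omega;V)$ if and only if $\A$ is
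$\CC$-elliptic, that is, $\A(\xi)$ is injective for all
$\xi\in\CC^n\setminus\{0\}$.
\item Gmeineder, Rai\c t\u a and Van Schaftingen \cite{GRVS} solved the same
problem on a half-space with normal $\nu$, again without boundary conditions.
The condition is that $\A$ be elliptic and $\A(\xi+i\nu)$ be injective for all
real $\xi$.
\item Brezis and Van Schaftingen \cite{BVS} treated particular boundary value
problems: div--curl and Hodge systems, and Dirichlet and Neumann problems with
a condition on the divergence of the data.
\end{itemize}
Van Schaftingen \cite[Open Problem 3; 3.3 in the arXiv version]{VS14} asked
under which boundary conditions an elliptic canceling operator satisfies the
Sobolev inequality on a half-space. He proposed to look for a class of
``canceling boundary conditions'', and to examine those satisfying the
Lopatinski\u\i--Shapiro condition. The introduction of \cite{GR} records the
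conjecture that \eqref{eq:GR} holds for every elliptic canceling operator under
all Lopatinski\u\i--Shapiro boundary conditions. The main theorem of \cite{GR}
is the case of the empty boundary condition. The general case is left open in
\cite{GRVS}.

\subsection{New results}
All coefficient spaces are finite dimensional complex Hilbert spaces. Real
operators are covered by complexification. We write $D=-i\partial$.

Let $\Omega\subset\R^n$ be a bounded $C^\infty$ domain with inner unit normal
$\nu$. Let $\A=\sum_{|\alpha|\le k}A_\alpha(x)D^\alpha$ act from $V$ to $W$,
with coefficients smooth on $\overline\Omega$. For $0\le\ell\le k-1$ let
\[
 \BB_\ell u=\sum_{|\alpha|\le\ell}B_{\ell\alpha}(x)\,(D^\alpha u)|_{\partial\Omega}
\]
have smooth coefficients and take values in a smooth Hermitian vector bundle
$E_\ell$ over $\partial\Omega$. The ranks are arbitrary and may be zero. Put
$\BB=(\BB_\ell)_\ell$. We denote by $\A^x(\xi)$ and $\BB^x_\ell(\xi)$ the parts
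of the symbols at $x$ of degree $k$ and $\ell$ respectively. We call $\BB$
\emph{normal} if $\BB_\ell^x(\nu):V\to E_{\ell,x}$ is onto for all $x$ and
$\ell$. Boundary data are measured in the trace norm of $W^{k,1}$,
\[
 \|g\|_{\T}=\sum_{\ell\le k-2}\|g_\ell\|_{\Bes^{k-1-\ell}_{1,1}}+\|g_{k-1}\|_{L^1}.
\]
For $x\in\partial\Omega$ and a real tangent vector $\eta\neq0$ at $x$, set
\begin{align*}
 \M_x(\eta)&=\{\phi\in\Sch([0,\infty);V):\A^x(\eta+\nu D_t)\phi=0\},\\
 \bs_x(\eta)\phi&=\big(\BB_\ell^x(\eta+\nu D_t)\phi\,(0)\big)_\ell
 \qquad\text{for }\phi\in C^\infty([0,\infty);V).
\end{align*}
Here $\Sch$ denotes (restrictions of) Schwartz functions. We use four
conditions at a point $x$.
\begin{itemize}
\item[(E)] $\A^x(\xi)$ is injective for every $\xi\in\R^n\setminus\{0\}$.
\item[(C)] $\bigcap_{\xi\in\R^n\setminus\{0\}}\A^x(\xi)V=\{0\}$.
\item[(LS)] $\bs_x(\eta)$ is injective on $\M_x(\eta)$ for every $\eta\ne0$.
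\item[(BC)] If $e\in E_{k-1,x}$ and $(0,\dots,0,e)\in\bs_x(\eta)\M_x(\eta)$ for
every $\eta\ne0$, then $e=0$.
\end{itemize}
The third is the Lopatinski\u\i--Shapiro condition for overdetermined systems.
The fourth, \emph{boundary cancellation}, is new.

\begin{theorem}\label{thm:domain}
The following are equivalent.
\begin{itemize}
\item[(a)] \textup{(E)} and \textup{(C)} hold at every point of
$\overline\Omega$, and \textup{(LS)} and \textup{(BC)} hold at every point of
$\partial\Omega$.
\item[(b)] There is $C$ such that for all $u\in C^\infty(\overline\Omega;V)$
\[
 \|u\|_{W^{k-1,n'}(\Omega)}\le
 C\big(\|\A u\|_{L^1(\Omega)}+\|\BB u\|_{\T(\partial\Omega)}+\|u\|_{L^1(\Omega)}\big).
\]
\item[(c)] For every $1<p\le\infty$, the inequality in \textup{(b)} holds with
the left side replaced by
$\|u\|_{\Bes^{k-n/p'}_{p,1}(\Omega)}+\|D^{k-1}u\|_{L^{n',1}(\Omega)}$.
\end{itemize}
If $\BB$ is normal, they are also equivalent to:
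\begin{itemize}
\item[(d)] Inequality \eqref{eq:GR} holds for all
$u\in C^\infty(\overline\Omega;V)$ with $\BB u=0$.
\end{itemize}
\end{theorem}

The characterization in \cite{GR} is the case of constant coefficients and
$E_0=\dots=E_{k-1}=0$; see Section~\ref{sec:ex}.

On the half-space, where Van Schaftingen posed his question, we need neither
normality nor a bound on the total order of $\BB$. Let $d=n-1$ and
$H=\{(y,t):y\in\R^d,\ t>0\}$. Let $\A$ and $\BB_0,\dots,\BB_L$ be homogeneous
with constant coefficients, of orders $k$ and $0,\dots,L$. Here $L$ is
arbitrary, but each $\BB_\ell$ contains $D_t$ to powers at most $k-1$. We call
such a pair $(\A,\BB)$ a \emph{model problem}, and define $\M(\eta)$ and
$\bs(\eta)$ as before. Boundary cancellation now takes the following form.
\begin{itemize}
\item[(BC$_0$)] If $v\in V$ and $\bs(\eta)[t^{k-1}v]\in\bs(\eta)\M(\eta)$ for
every $\eta\ne0$, then $\bs(\eta)[t^{k-1}v]=0$ for every $\eta\ne0$.
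\end{itemize}

\begin{theorem}\label{thm:half}
For a model problem, consider the inequality
\begin{equation}\label{eq:half}
 \|D^{k-1}u\|_{L^{n'}(H)}\le C\|\A u\|_{L^1(H)}
 \quad\text{for all }u\in C_c^\infty(\overline H;V)\text{ with }\BB u=0 .
\end{equation}
\begin{itemize}
\item[(i)] Assume \textup{(LS)}. Then \eqref{eq:half} holds if and only if
\textup{(E)}, \textup{(C)} and \textup{(BC$_0$)} hold. In that case it also
holds with $L^{n',1}$ in place of $L^{n'}$.
\item[(ii)] If the rank of $\bs(\eta)$ on $C^\infty([0,\infty);V)$ does not
depend on $\eta\ne0$, then \eqref{eq:half} implies \textup{(LS)}.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:conj}
The conjecture recorded in \cite{GR} is true when all boundary operators have
order at most $k-2$, and false in general. On every smooth bounded domain in
$\R^n$ there are an elliptic canceling operator $\A$ with constant coefficients
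and a normal $\BB$ satisfying \textup{(LS)} for which \textup{(d)} fails. If
$n\ge3$, one can take $k=1$.
\end{corollary}

We do not treat nonsmooth boundaries. Theorem~\ref{thm:half} does not decide
\eqref{eq:half} when (LS) fails and the rank of $\bs(\eta)$ also varies.

\subsection{Method}
The proofs in \cite{GR,GRVS} extend $u$ across the boundary while keeping
$\A u$ in $L^1$. We proceed differently. After subtracting an $L^1$ function
from $D_t^{k-1}u|_{t=0}$, the Cauchy data of $u$ are, up to a controlled error,
a singular integral of an $L^1$ function $G$ on the boundary. The function $G$
approximately satisfies a pseudodifferential constraint, and (BC) says that this
constraint excludes Dirac masses. We then apply one inequality,
Lemma~\ref{lem:key}, first in $\R^{n-1}$ and then in $\R^n$. Ornstein's
non-inequality \cite{Orn} prevents freezing coefficients in $L^1$, so we work in
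a sum of $L^1$ and a tangential Besov space.

When the constraint holds exactly, Lemma~\ref{lem:key} is a case of Stolyarov's
theorem \cite{St1}. We need an error term, in the spirit of the strong estimates
of \cite{BB}, and we give a short direct proof. It uses three known ideas. The
first is to modify a kernel by means of the constraint, as in \cite{BM}. The
second is to telescope powers of local masses, as in \cite{St2}; see also
\cite{LZ}. The third is the monotonicity of $L^1$ norms along a semigroup, as in
\cite{St1}.

\section{Conventions}\label{sec:conv}

On $\R^m$, fix a radial, radially nonincreasing $\chi\in C_c^\infty$ with
$\chi=1$ for $|\xi|\le1$ and $\chi=0$ for $|\xi|\ge2$. Put $\Delta_0=\chi(D)$ and
$\Delta_j=\chi(2^{-j}D)-\chi(2^{1-j}D)$ for $j\ge1$. Then
$\|F\|_{\Bes^s_{p,1}}=\sum_{j\ge0}2^{js}\|\Delta_jF\|_p$. Besov spaces on
domains are defined by restriction, and on $\partial\Omega$ by charts. For a
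given $p$ we abbreviate
\[
 [F]=\sum_{j\ge1}2^{-jm/p'}\|\Delta_jF\|_{L^p(\R^m)},
\]
where $m$ is the dimension of the space on which $F$ is defined.

If $j\ge1$ and $\mathfrak m(2^j\cdot)$ has $C^{m+1}$ norm at most $c$ on
$\{1/4\le|\xi|\le4\}$, then
\begin{equation}\label{eq:mult}
 \|\mathfrak m(D)\Delta_jF\|_q\lesssim c\|\Delta_jF\|_q,\qquad1\le q\le\infty .
\end{equation}
A \emph{symbol} will mean a smooth matrix function on $\R^m\setminus\{0\}$ that
is positively homogeneous of degree $0$. By \eqref{eq:mult},
$[Q(D)F]\lesssim[F]$ for every symbol $Q$. For an injective matrix $\Theta$ we
put $\Theta^\dagger=(\Theta^*\Theta)^{-1}\Theta^*$.

We use Bernstein's inequality and the following standard facts; see \cite{Tr}.
\begin{itemize}
\item[(F1)] $\Bes^s_{p,1}\subset\Bes^{s-m/p+m/q}_{q,1}$ for $p\le q$, and
$\Bes^l_{p,1}\subset W^{l,p}$ for integers $l\ge0$. On $\R^n$,
$\Bes^{1-n/p'}_{p,1}\subset L^{n',1}$ for $p<n'$. (For the last one, interpolate
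each $\Delta_jF$ between $L^p$ and $L^\infty$.)
\item[(F2)] For $1<p<\infty$, the trace maps $\Bes^s_{p,1}$ to
$\Bes^{s-1/p}_{p,1}$ if $s>1/p$, and $W^{l,p}$ to $\Bes^{l-1/p}_{p,p}$ if
$l\ge1$.
\item[(F3)] $\|aF\|_{\Bes^s_{p,1}}\lesssim\|a\|_{C^l}\|F\|_{\Bes^s_{p,1}}$ if
$|s|<l$. Besov spaces are locally invariant under diffeomorphisms.
\item[(F4)] $\|F(\cdot/\lambda)\|_{\Bes^s_{1,1}}\lesssim
\lambda^{m-s}\|F\|_{\Bes^s_{1,1}}$ for $s>0$ and $0<\lambda\le1$.
\end{itemize}

\section{An inequality for approximately constrained fields}

\begin{lemma}\label{lem:key}
Let $m\ge1$ and $1<p\le2$. Let $Q$ be a symbol on $\R^m$, acting on a space $E$,
with $\bigcap_{\xi\ne0}\ker Q(\xi)=\{0\}$. Then
\[
 [F]\lesssim\|F\|_1+[Q(D)F]\qquad\text{for all }F\in L^1(\R^m;E).
\]
\end{lemma}

\begin{proof}
Assume $F\ne0$. Put $a_j=2^{-jm/p'}\|\Delta_jF\|_p$ for $j\ge0$ and
$b_j=2^{-jm/p'}\|Q(D)\Delta_jF\|_p$ for $j\ge1$. Let $d\mu=|F|\,dx$,
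$\omega(x)=(1+|x|)^{-m-1}$, and
\[
 M_j(x)=\int\omega(2^j(x-z))\,d\mu(z),\qquad
 \mathcal E_j=\int M_j^{p-1}\,d\mu .
\]
Both are positive and nonincreasing in $j$. Write $M=M_0$. Since
$\omega(x+z)\ge\omega(x)\omega(z)$,
\begin{equation}\label{eq:harnack}
 \omega(x-z)\le M(x)/M(z)\le\omega(x-z)^{-1}.
\end{equation}
We also have
\begin{equation}\label{eq:energy}
 \|M\|_p^p=\int\omega*M^{p-1}\,d\mu\approx\mathcal E_0 .
\end{equation}
The lower bound follows from \eqref{eq:harnack}. The upper bound follows from
Jensen's inequality and $\omega*\omega\lesssim\omega$.

\emph{Step 1: one scale.} Let $\hat\psi(\xi)=\chi(\xi)-\chi(2\xi)\ge0$. By the
hypothesis on $Q$, the matrix $\Gamma=(2\pi)^{-m}\int\hat\psi\,Q^*Q\,d\xi$ is
positive definite. Define a Schwartz function $\Psi$ by
$\hat\Psi=\Gamma^{-1}Q^*Q\hat\psi$. Then
\[
 \Psi(0)=I,\qquad\|\Psi*F\|_p\lesssim\|Q(D)(\psi*F)\|_p .
\]
Since $\psi$ is real,
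\[
 |\psi*F(x)|^2=\int\psi(x-z)^2\langle\Psi*F(z),F(z)\rangle\,dz
 +\iint\langle\kappa_x(y,z)F(y),F(z)\rangle\,dy\,dz,
\]
where $\kappa_x(y,z)=\psi(x-z)\big(\psi(x-y)I-\psi(x-z)\Psi(z-y)\big)$. This
kernel vanishes at $y=z$. Using the mean value theorem for $|y-z|\le1$ and rapid
decay for $|y-z|>1$, we get
\[
 |\kappa_x(y,z)|\lesssim\omega(x-z)^2\,\omega(y-z)\min(1,|y-z|).
\]
Moreover $\omega(x)\min(1,|x|)\lesssim\omega(x)-\omega(2x)$. Hence
\[
 |\psi*F(x)|^2\lesssim\int\omega(x-z)^2\big(M_0(z)-M_1(z)+|\Psi*F(z)|\big)\,d\mu(z).
\]
Multiply by $M(x)^{p-2}$, which is at most $\omega(x-z)^{-1}M(z)^{p-2}$ by
\eqref{eq:harnack}, and integrate in $x$:
\begin{equation}\label{eq:weighted}
 \int|\psi*F|^2M^{p-2}\,dx\lesssim
 \int M_0^{p-2}(M_0-M_1)\,d\mu+\int|\Psi*F|\,M^{p-2}\,d\mu .
\end{equation}
By concavity of $s\mapsto s^{p-1}$, the first term on the right is at most
$(\mathcal E_0-\mathcal E_1)/(p-1)$. The spectrum of $\Psi*F$ lies in a fixed
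ball, so $|\Psi*F|\lesssim\omega^2*|\Psi*F|$. By \eqref{eq:harnack},
$\int\omega(x-z)^2M(z)^{p-2}\,d\mu(z)\le M(x)^{p-1}$. So the second term is
$\lesssim\|\Psi*F\|_p\|M\|_p^{p-1}$. H\"older's inequality gives
\[
 \|\psi*F\|_p^2\le\|M\|_p^{2-p}\int|\psi*F|^2M^{p-2}\,dx .
\]
We combine these estimates with \eqref{eq:energy} and apply the result to
$2^{-jm}F(2^{-j}\cdot)$. This yields
\[
 a_j^2\lesssim\mathcal E_j^{(2-p)/p}(\mathcal E_j-\mathcal E_{j+1})
 +\mathcal E_j^{1/p}b_j,\qquad j\ge1 .
\]

\emph{Step 2: a block of scales.} Let $J,N\ge1$, $r=2^{-J}$ and
$I_J=\{J,\dots,J+N-1\}$. All constants below are independent of $J$ and $N$. By
monotonicity and telescoping,
\[
 \sum_{I_J}a_j^2\lesssim\mathcal E_J^{2/p}+\mathcal E_J^{1/p}\sum_{I_J}b_j .
\]
Let $P_r=e^{-r|D|}$ be the Poisson semigroup. Its kernel is comparable to
$r^{-m}\omega(\cdot/r)$, so \eqref{eq:energy} gives
$\mathcal E_J^{1/p}\approx r^{m/p'}\|P_r|F|\|_p$. By the Cauchy--Schwarz
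inequality,
\begin{equation}\label{eq:block}
 \sum_{I_J}a_j\lesssim N^{1/2}\Big(r^{m/p'}\big\|P_r|F|\big\|_p+\sum_{I_J}b_j\Big).
\end{equation}

\emph{Step 3: absorption.} Apply \eqref{eq:block} to $P_\rho F$, where
$\rho=2^{-J-N}$. This does not increase $b_j$. By \eqref{eq:mult} we have
$a_j(F)\lesssim a_j(P_\rho F)$ for $j\in I_J$. Put
$\lambda_j=\|P_{2^{-j}}F\|_1$. This sequence is nondecreasing and bounded by
$\|F\|_1$. The function
\[
 \delta=P_{r-\rho}|P_\rho F|-|P_rF|
\]
is nonnegative and has integral $\lambda_{J+N}-\lambda_J$. The kernels of $P_r$
and $P_{2r-\rho}$ are comparable, so
$P_r|P_\rho F|\lesssim P_r(|P_rF|+\delta)$. Since
$r^{m/p'}\|P_r\delta\|_p\lesssim\|\delta\|_1$, we obtain
\begin{equation}\label{eq:block2}
 \sum_{I_J}a_j\lesssim N^{1/2}\Big(c_J+\lambda_{J+N}-\lambda_J+\sum_{I_J}b_j\Big),
 \qquad c_J=r^{m/p'}\|P_rF\|_p .
\end{equation}
Let $S=\sum_{j\ge0}a_j$. From
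$\|P_r\Delta_jF\|_p\lesssim(1+2^jr)^{-m}\|\Delta_jF\|_p$ we get
\[
 \sum_{J\ge1}c_J\lesssim\sum_{j\ge0}a_j\sum_{J\ge1}2^{(j-J)m/p'}(1+2^{j-J})^{-m}\lesssim S .
\]
Also $\sum_J(\lambda_{J+N}-\lambda_J)\le N\|F\|_1$. Sum \eqref{eq:block2} over
$J\ge1$ and divide by $N$. Every $j$ lies in at most $N$ blocks, and every
$j\ge N$ lies in exactly $N$. For $j<N$ we use $a_j\lesssim\|F\|_1$. The result
is
\[
 S\le CN^{-1/2}S+CN\big(\|F\|_1+[Q(D)F]\big).
\]
If $S<\infty$, we conclude by fixing $N\ge4C^2$. In general we apply this to
$P_\eps F$, for which $S$ is finite, and let $\eps\to0$ using Fatou's lemma.
\end{proof}

From now on we fix
\[
 1<p<n',\qquad\sigma=n/p'\in(0,1),\qquad\text{so that}\quad\sigma+1/p=1+d/p' .
\]

\begin{corollary}\label{cor:interior}
Let $\A$ be homogeneous with constant coefficients and satisfy \textup{(E)} and
\textup{(C)}. If $u\in W^{k,1}(\R^n;V)$ and $\A u=f_1+f_2$, then
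\[
 \|u\|_{\Bes^{k-\sigma}_{p,1}}\lesssim\|f_1\|_1+\|f_2\|_{\Bes^{-\sigma}_{p,1}}+\|u\|_p .
\]
\end{corollary}

\begin{proof}
Let $Q(\xi)=I-\A(\xi)\A(\xi)^\dagger$. Its kernel is $\A(\xi)V$, and
$[Q(D)f_1]=[Q(D)f_2]\lesssim[f_2]$. Lemma~\ref{lem:key} gives
$[\A u]\lesssim\|f_1\|_1+[f_2]$. By \eqref{eq:mult},
$\|\Delta_ju\|_p\lesssim2^{-jk}\|\Delta_j\A u\|_p$ for $j\ge1$.
\end{proof}

\section{The model problem on the half-line}\label{sec:ode}

Let $(\A,\BB)$ be a model problem, and write
$\A(\eta,\tau)=\sum_{\ell=0}^kA_\ell(\eta)\tau^\ell$. The matrix $A_k$ is
constant. For $\eta\in\R^d\setminus\{0\}$ define
\[
 \gamma_\eta\phi=\big(|\eta|^{k-1-\ell}D_t^\ell\phi(0)\big)_{\ell=0}^{k-1}\in V^k,
 \qquad\mathcal C(\eta)=\gamma_\eta\M(\eta),\qquad\iota v=(0,\dots,0,v)\in V^k .
\]
For $\lambda>0$, the map $\phi\mapsto\lambda^{1-k}\phi(\lambda\,\cdot)$ takes
$\M(\eta)$ onto $\M(\lambda\eta)$ and turns $\gamma_\eta$ into
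$\gamma_{\lambda\eta}$. Hence $\mathcal C(\lambda\eta)=\mathcal C(\eta)$. We
define a symbol $\mathcal B$, acting on $V^k$, by
\[
 \mathcal B(\eta)\gamma_\eta\phi=\big(|\eta|^{k-1-\ell}\,\BB_\ell(\eta,D_t)\phi\,(0)\big)_{\ell=0}^{L}.
\]
To treat both theorems together, we factor
\begin{equation}\label{eq:factor}
 \mathcal B(\eta)\iota=\beta(\eta)b
\end{equation}
with a constant linear map $b:V\to E$ and a symbol $\beta$, in one of two ways.

\emph{Case 1} (for Theorem~\ref{thm:domain}, where $L=k-1$). Take $E=E_{k-1}$,
$b=\BB_{k-1}(0,1)$ and $\beta(\eta)e=(0,\dots,0,e)$.

\emph{Case 2} (for Theorem~\ref{thm:half}). Let $E\subset V$ be the orthogonal
complement of $\bigcap_{\eta\neq0}\ker(\mathcal B(\eta)\iota)$. Let $b$ be the
orthogonal projection onto $E$, and $\beta(\eta)=\mathcal B(\eta)\iota|_E$.

In both cases $\beta(\cdot)e\not\equiv0$ if $e\ne0$, and (LS) implies that
$\mathcal B(\eta)$ is injective on $\mathcal C(\eta)$. Condition (BC) in Case~1,
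and condition (BC$_0$) in Case~2, is equivalent to
\begin{equation}\label{eq:BC}
 \{e\in E:\ \beta(\eta)e\in\mathcal B(\eta)\mathcal C(\eta)\text{ for all }\eta\ne0\}=\{0\}.
\end{equation}

The dimension of $\mathcal C(\eta)$ may vary with $\eta$, so there need not be a
smooth projection onto it. The next lemma is a substitute. Under (E) the matrix
$A_k$ is injective, and we put $\Lambda=A_k^\dagger$.

\begin{lemma}\label{lem:ode}
Assume \textup{(E)}. There are a symbol $R(\eta):V^k\to V^k$ and smooth
functions $\Phi(\eta,t):V^k\to V$ and $K(\eta,t):W\to V^k$ on
$S^{d-1}\times[0,\infty)$ with the following properties. The functions $\Phi$,
$K$ and all their derivatives are $O(e^{-ct})$ for some $c>0$, and for
$|\eta|=1$:
\begin{itemize}
\item[(i)] $\phi=\Phi(\eta,\cdot)\gamma_\eta\phi$ for all $\phi\in\M(\eta)$;
\item[(ii)] $\ker R(\eta)=\mathcal C(\eta)$;
\item[(iii)] $R(\eta)\gamma_\eta\phi=\int_0^\infty K(\eta,t)\,\A(\eta,D_t)\phi(t)\,dt$
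for all $\phi\in\Sch([0,\infty);V)$;
\item[(iv)] $K(\eta,0)=-iR(\eta)\iota\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
We drop $\eta$ from the notation and write $\A=\A(\eta,D_t)$. For smooth $\phi$
put $f=\A\phi$ and $U(s)=(D_t^\ell\phi(s))_{\ell<k}$. Since
$D_t^k\phi=\Lambda f-\sum_{\ell<k}\Lambda A_\ell D_t^\ell\phi$, we have
$D_sU=\mathsf AU+\iota\Lambda f$ for a matrix $\mathsf A$ that is smooth in
$\eta$. With $\mathsf E(s)=e^{is\mathsf A}$,
\begin{equation}\label{eq:duhamel}
 U(s)=\mathsf E(s)\gamma\phi+i\int_0^s\mathsf E(s-t)\iota\Lambda f(t)\,dt .
\end{equation}

Consider the square system $\A^*\A\phi=0$, where $\A^*$ is the formal adjoint.
Its leading coefficient $A_k^*A_k$ is invertible. Its characteristic determinant
is positive on the real axis, so exactly $k\dim V$ of its roots lie in the upper
half-plane. The decaying solutions therefore form a space of dimension
$k\dim V$. They are given by the integral of $e^{it\tau}$ times the resolvent of
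the companion matrix over a contour in the open upper half-plane, which can be
chosen independently of $\eta\in S^{d-1}$. So they depend smoothly on $\eta$ and
decay exponentially with all derivatives.

If a decaying solution has $\gamma\phi=0$, integration by parts gives
$\A\phi=0$, and then $\phi=0$ by \eqref{eq:duhamel}. Thus $\gamma$ is an
isomorphism from the decaying solutions onto $V^k$. Let $\Phi$ be its inverse.
Then (i) holds.

Put $K^0(t)=(\A\Phi(t))^*$ and $R^0=\int_0^\infty K^0(K^0)^*\,dt\ge0$. The kernel
of $R^0$ is $\{z:\A\Phi z=0\}=\mathcal C$. For $\phi\in\Sch$, the function
$\phi-\Phi\gamma\phi$ has zero Cauchy data. Integrating by parts,
$\A(\phi-\Phi\gamma\phi)$ is orthogonal in $L^2(0,\infty)$ to every $\A\Phi z$.
This means that $R^0\gamma\phi=\int_0^\infty K^0f\,dt$. Applied to
$\phi(\cdot+s)$, it gives
\begin{equation}\label{eq:shift}
 R^0U(s)=\int_s^\infty K^0(t-s)f(t)\,dt .
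\end{equation}
Fix a nonzero, nonnegative $\varrho\in C_c^\infty(1,2)$ and define
\begin{align*}
 R&=\int\varrho(s)\,\mathsf E(s)^*R^0\,\mathsf E(s)\,ds,\\
 K(t)&=\int_0^t\varrho(s)\,\mathsf E(s)^*K^0(t-s)\,ds
 -i\int_t^\infty\varrho(s)\,\mathsf E(s)^*R^0\,\mathsf E(s-t)\iota\Lambda\,ds .
\end{align*}
Then $K$ has the stated smoothness and decay, and (iv) holds. Property (iii)
follows from \eqref{eq:duhamel}, \eqref{eq:shift} and Fubini's theorem. The
space $\M$ is invariant under $\phi\mapsto\phi(\cdot+s)$ for $s\ge0$, and
$\mathsf E(s)$ is invertible, so $\mathsf E(s)\mathcal C=\mathcal C$. Hence each
nonnegative matrix $\mathsf E(s)^*R^0\mathsf E(s)$ has kernel $\mathcal C$. This
proves (ii). Finally, extend $R$ to $\eta\neq0$ by homogeneity.
\end{proof}

By scaling, (iii) holds for all $\eta\ne0$ with $K(\eta,t)$ replaced by
\[
 K_t(\eta)=K(\eta/|\eta|,t|\eta|).
\]
Under (E) and (LS), the symbol $\Theta(\eta)z=(R(\eta)z,\mathcal B(\eta)z)$ is
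injective. With $\tilde\beta(\eta)e=(0,\beta(\eta)e)$ we have
\begin{equation}\label{eq:Theta}
 \beta(\eta)e\in\mathcal B(\eta)\mathcal C(\eta)
 \iff\tilde\beta(\eta)e\in\operatorname{im}\Theta(\eta).
\end{equation}

\section{A half-space estimate that is stable under perturbation}

\subsection{Norms}
Let $\Delta_j'$ denote $\Delta_j$ acting in the variable $y\in\R^d$ only. For
$f,u\in\Sch(\overline H)$ and $g\in\Sch(\R^d)$ put
\begin{align*}
 \|f\|_Y&=\sum_{j\ge0}2^{-j\sigma}\|\Delta'_jf\|_{L^p(H)},&
 \|f\|_Z&=\inf_{f=f_1+f_2}\big(\|f_1\|_{L^1(H)}+\|f_2\|_Y\big),\\
 \|u\|_X&=\|u\|_{\Bes^{k-\sigma}_{p,1}(H)}+\|D_t^ku\|_Z,&
 \|g\|_{Z_0}&=\inf_{g=g_1+g_2}\big(\|g_1\|_1+\|g_2\|_{\Bes^{-d/p'}_{p,1}}\big).
\end{align*}
The infima are over decompositions into Schwartz functions. All these quantities
are finite. We use the norm $Y$ on the lower half-space as well. Let $\mathscr D$
be the set of $u\in C_c^\infty(\overline H;V)$ supported in $\{|x|<1\}$.

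For $\rho\in C_c^\infty(\R^d)$ supported in $\{|\eta|\le2\}$ define
\[
 \Pi_\rho f=\int_0^2\rho(tD_y)f(\cdot,t)\,dt .
\]
This operator maps $\Sch(\overline H)$ to $\Sch(\R^d)$, and
\begin{equation}\label{eq:sweep}
 \|\Pi_\rho f\|_1\lesssim\|f\|_{L^1(H)},\qquad
 \|\Pi_\rho f\|_{\Bes^{-d/p'}_{p,1}}\lesssim\|f\|_Y .
\end{equation}
Indeed, the kernels of $\rho(tD_y)$ are bounded in $L^1$. Only $t\le2^{2-j}$
contributes to $\Delta_j\Pi_\rho f$, so H\"older's inequality gives
$\|\Delta_j\Pi_\rho f\|_p\lesssim2^{-j/p'}\|\Delta_j'f\|_{L^p(H)}$.

\begin{lemma}\label{lem:norms}\leavevmode
\begin{itemize}
\item[(i)] The extension of $f$ by zero has $\Bes^{-\sigma}_{p,1}(\R^n)$ norm
$\lesssim\|f\|_Y$.
\item[(ii)] For $a\in C_c^\infty$ we have
$\|af\|_Z\lesssim\|a\|_{C^1}\|f\|_Z$ and
$\|ag\|_{Z_0}\lesssim\|a\|_{C^1}\|g\|_{Z_0}$.
\item[(iii)] If $|\alpha|\le k$ and $\alpha_n<k$, then
$\|D^\alpha u\|_Y\lesssim\|u\|_{\Bes^{k-\sigma}_{p,1}(H)}$. Hence
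$\|D^\alpha u\|_Z\lesssim\|u\|_X$ for all $|\alpha|\le k$.
\item[(iv)] If $u\in\mathscr D$ and $|\alpha|\le k-1$, then
$\|D^\alpha u(\cdot,0)\|_{Z_0}\lesssim\|u\|_X$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) On $\R^n$ we have $\Delta_l\Delta_j'=0$ unless $l\ge j-1$, and
$\sum_{l\ge j-1}2^{-l\sigma}\lesssim2^{-j\sigma}$.

(ii) We have
\[
 \|\Delta_j'(a\Delta_l'f)\|_p\lesssim\|a\|_{C^1}\min(1,2^{j-l})\|\Delta_l'f\|_p .
\]
For $l>j$ this follows by writing $\Delta_l'f=\operatorname{div}_yF$ with
$\|F\|_p\lesssim2^{-l}\|\Delta'_lf\|_p$, and using
$a\operatorname{div}_yF=\operatorname{div}_y(aF)-\nabla_ya\cdot F$. Since
$0<\sigma<1$, summation gives the bound in $Y$, and hence in $Z$. The bound in
$Z_0$ follows from (F3).

(iii) For $|\alpha|<k$ use $\|f\|_Y\lesssim\|f\|_p$. If $|\alpha|=k$, then
$D^\alpha$ contains a tangential derivative. For any extension $\tilde u$ of $u$,
\[
 \|\Delta_j'D^\alpha\tilde u\|_p\lesssim2^j\sum_{l\ge j-1}2^{l(k-1)}\|\Delta_l\tilde u\|_p .
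\]
Multiply by $2^{-j\sigma}$ and sum, using $\sigma<1$.

(iv) Let $w=D^\alpha u$. Integrating $\partial_t\big(\chi(tD_y)w(\cdot,t)\big)$
over $(0,2)$ gives
\[
 w(\cdot,0)=-\Pi_\chi\partial_tw-\sum_{l=1}^d\Pi_{\partial_l\chi}D_{y_l}w .
\]
Now apply \eqref{eq:sweep} and (iii).
\end{proof}

\subsection{Liftings}
We use two classical liftings of Cauchy data; compare \cite[Section 2.1]{GRVS}.
Fix $\theta\in C_c^\infty(-1,1)$ equal to $1$ near $0$. For
$h_0,\dots,h_{k-1},v\in\Sch(\R^d;V)$ put
\[
 \mathcal Ph=\sum_{\ell<k}\sum_{j\ge0}\frac{(it)^\ell}{\ell!}\theta(2^jt)\Delta_jh_\ell(y),
 \qquad
 \mathcal G_\eps v=\frac{(it)^{k-1}}{(k-1)!}\theta(t/\eps)v(y).
\]
These are Schwartz functions on $\R^n$. Their Cauchy data
$(D_t^\ell\,\cdot\,|_{t=0})_{\ell<k}$ are $h$ and $\iota v$ respectively. The
summand $w_{\ell j}$ of $\mathcal Ph$ satisfies
$\|D^\alpha w_{\ell j}\|_q\lesssim2^{j(|\alpha|-\ell-1/q)}\|\Delta_jh_\ell\|_q$,
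and $\Delta_l'w_{\ell j}=0$ for $|l-j|>1$. Therefore, on either half-space,
\begin{align}
 \|D^k\mathcal Ph\|_Y+\|\mathcal Ph\|_p
 &\lesssim\sum_\ell\|h_\ell\|_{\Bes^{k-1-\ell-d/p'}_{p,1}},\label{eq:lift1}\\
 \|\mathcal Ph\|_{W^{k,1}}&\lesssim\sum_\ell\|h_\ell\|_{\Bes^{k-1-\ell}_{1,1}}.\label{eq:lift2}
\end{align}
Since $\|D_y^{\alpha}D_t^l\mathcal G_\eps v\|_q\lesssim
\eps^{k-1-l+1/q}\|D^\alpha v\|_q$, we also have
\begin{equation}\label{eq:lift3}
 \limsup_{\eps\to0}\|\mathcal G_\eps v\|_{W^{k,1}}\lesssim\|v\|_1,\qquad
 \lim_{\eps\to0}\|\mathcal G_\eps v\|_{W^{k-1,q}}=0\quad(q<\infty).
\end{equation}

\subsection{The main estimate}

\begin{proposition}\label{prop:main}
In Case 1 or Case 2, assume \textup{(E)}, \textup{(C)}, \textup{(LS)} and
\eqref{eq:BC}. For $u\in\mathscr D$ let
$U=\big(|D_y|^{k-1-\ell}D_t^\ell u(\cdot,0)\big)_{\ell<k}$. Then for every
$g\in\Sch(\R^d;E)$
\[
 \|u\|_X\lesssim\|\A u\|_Z+\|g\|_1+[\mathcal B(D)U-\beta(D)g]+\|u\|_{W^{k-1,p}(H)} .
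\]
\end{proposition}

\begin{proof}
Write $\A u=f_1+f_2$ with $f_1,f_2\in\Sch(\overline H)$, and set
\[
 \mathcal N=\|f_1\|_1+\|f_2\|_Y+\|g\|_1+[\mathcal B(D)U-\beta(D)g]+\|u\|_{W^{k-1,p}} .
\]
We must show that $\|u\|_X\lesssim\mathcal N$. Define
\[
 v=-i\Lambda\Pi_\chi f_1\in\Sch(\R^d;V),\qquad\mathbf h=U-\iota v .
\]
By \eqref{eq:sweep}, $\|v\|_1\lesssim\mathcal N$.

\emph{Step 1: $[R(D)\mathbf h]\lesssim\mathcal N$.} Apply
Lemma~\ref{lem:ode}(iii) to the Fourier transform of $u$ in $y$. By
Lemma~\ref{lem:ode}(iv), $R(D)\iota v=K_0(D)\Pi_\chi f_1$. Since
$\chi(t\eta)=0$ for $t\ge2$ and $|\eta|\ge1$, we get for $j\ge1$
\begin{align*}
 R(D)\Delta_j\mathbf h={}&\int_0^\infty\big(K_t(D)-K_0(D)\chi(tD)\big)\Delta_j'f_1(\cdot,t)\,dt\\
 &+\int_0^\infty K_t(D)\Delta_j'f_2(\cdot,t)\,dt=:F_{1,j}+F_{2,j}.
\end{align*}
Put $s=2^jt$ and $\eta=2^j\zeta$, with $1/4\le|\zeta|\le4$. Both multipliers are
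smooth functions of $(\zeta,s)$ that do not depend on $j$. They decay
exponentially in $s$ together with all derivatives, and the first one vanishes
at $s=0$. So \eqref{eq:mult} applies with the constants $Cse^{-cs}$ and
$Ce^{-cs}$ respectively, for some $c>0$. By Bernstein's inequality,
\[
 \sum_{j\ge1}2^{-jd/p'}\|F_{1,j}\|_p\lesssim\sum_{j\ge1}\|F_{1,j}\|_1
 \lesssim\int_0^\infty\sum_{j\ge1}2^jte^{-c2^jt}\,\|f_1(\cdot,t)\|_1\,dt\lesssim\|f_1\|_1 .
\]
By H\"older's inequality in $t$,
$\|F_{2,j}\|_p\lesssim2^{-j/p'}\|\Delta_j'f_2\|_{L^p(H)}$. Hence
$\sum_j2^{-jd/p'}\|F_{2,j}\|_p\lesssim\|f_2\|_Y$.

\emph{Step 2: $[\mathbf h]\lesssim\mathcal N$.} Let $G=g-bv$, so that
$\|G\|_1\lesssim\mathcal N$. By \eqref{eq:factor},
\[
 \mathcal B(D)\mathbf h=\beta(D)G+\big(\mathcal B(D)U-\beta(D)g\big).
\]
Together with Step 1, this gives
\begin{equation}\label{eq:system}
 \Theta(D)\mathbf h=\tilde\beta(D)G+\mathbf r,\qquad[\mathbf r]\lesssim\mathcal N .
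\end{equation}
Consider the symbol $Q=(I-\Theta\Theta^\dagger)\tilde\beta$. By
\eqref{eq:Theta} and \eqref{eq:BC}, $\bigcap_\eta\ker Q(\eta)=\{0\}$. Applying
$I-\Theta\Theta^\dagger$ to \eqref{eq:system} gives
$[Q(D)G]\lesssim\mathcal N$. Lemma~\ref{lem:key} on $\R^d$ now yields
$[G]\lesssim\mathcal N$. Applying $\Theta^\dagger$ to \eqref{eq:system} gives
$[\mathbf h]\lesssim\mathcal N$.

\emph{Step 3: low frequencies.} Let $h_\ell=D_t^\ell u(\cdot,0)$ for
$\ell\le k-2$ and $h_{k-1}=D_t^{k-1}u(\cdot,0)-v$. Thus
$\mathbf h=(|D|^{k-1-\ell}h_\ell)_\ell$. For $\ell\le k-2$ we have
$\|h_\ell\|_p\lesssim\|u\|_{W^{k-1,p}}$. Next,
$h_{k-1}=-i\int_0^1D_t^ku\,dt-v$, and
\begin{equation}\label{eq:normal}
 D_t^ku=\Lambda(f_1+f_2)-\sum_{\ell<k}\Lambda A_\ell(D_y)D_t^\ell u .
\end{equation}
The operator $\Delta_0$ maps $L^1$ to $L^p$, and $\Delta_0A_\ell(D_y)$ is bounded
on $L^p$. So $\|\Delta_0h_{k-1}\|_p\lesssim\mathcal N$. With Step 2 we conclude
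that
\[
 \sum_{\ell<k}\|h_\ell\|_{\Bes^{k-1-\ell-d/p'}_{p,1}}\lesssim\mathcal N .
\]

\emph{Step 4: the interior.} Define $\tilde u=u$ for $t\ge0$ and
$\tilde u=\mathcal Ph+\mathcal G_\eps v$ for $t<0$. The Cauchy data of the two
pieces agree, so $\tilde u\in W^{k,1}(\R^n)$ and
\[
 \A\tilde u=\big(1_{t>0}f_1+1_{t<0}\A\mathcal G_\eps v\big)
 +\big(1_{t>0}f_2+1_{t<0}\A\mathcal Ph\big).
\]
For small $\eps$, the first bracket has $L^1$ norm $\lesssim\mathcal N$, by
\eqref{eq:lift3}. The second has $\Bes^{-\sigma}_{p,1}(\R^n)$ norm
$\lesssim\mathcal N$, by \eqref{eq:lift1} and Lemma~\ref{lem:norms}(i). The same
estimates give $\|\tilde u\|_p\lesssim\mathcal N$. Corollary~\ref{cor:interior}
shows that $\|u\|_{\Bes^{k-\sigma}_{p,1}(H)}\lesssim\mathcal N$. Finally,
\eqref{eq:normal} and Lemma~\ref{lem:norms}(iii) give
$\|D_t^ku\|_Z\lesssim\mathcal N$.
\end{proof}

\section{Sufficiency}\label{sec:suff}

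\subsection{The half-space}
Assume (E), (C), (LS) and (BC$_0$). Let $u\in C_c^\infty(\overline H;V)$ with
$\BB u=0$. For small $\lambda$, the function
$u_\lambda=\lambda^{k-n}u(\cdot/\lambda)$ lies in $\mathscr D$ and satisfies
$\BB u_\lambda=0$. Apply Proposition~\ref{prop:main} in Case 2 with $g=0$. By
(F1),
\[
 \|D^{k-1}u_\lambda\|_{L^{n',1}(H)}\lesssim\|\A u_\lambda\|_{L^1(H)}+\|u_\lambda\|_{W^{k-1,p}(H)} .
\]
The first two norms do not depend on $\lambda$, and the third is
$O(\lambda^{1-\sigma})$. Letting $\lambda\to0$ proves sufficiency in
Theorem~\ref{thm:half}(i).

\subsection{Theorem~\ref{thm:domain}: (a) implies (c), and (c) implies (b)}
Let $x_0\in\partial\Omega$. Choose a diffeomorphism $\kappa$ from a
neighbourhood of $0$ in $\overline H$ onto a neighbourhood of $x_0$ in
$\overline\Omega$, with $\kappa(0)=x_0$ and $d\kappa(0)$ orthogonal. Trivialize
the bundles $E_\ell$ near $x_0$. In these coordinates, the principal parts frozen
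at $0$ form a model problem $(\A^0,\BB^0)$ with $L=k-1$. It satisfies each of the
four conditions exactly when $(\A,\BB)$ does so at $x_0$.

Assume (a), and put
\[
 \|g\|_{\mathcal Z}=\sum_{\ell\le k-2}\|g_\ell\|_{\Bes^{k-1-\ell-d/p'}_{p,1}}+\|g_{k-1}\|_{Z_0}.
\]
By (F1), $\|g\|_{\mathcal Z}\lesssim\|g\|_\T$. Apply Proposition~\ref{prop:main}
in Case 1, taking for $g$ the $L^1$ part of a decomposition of $\BB^0_{k-1}u$.
This gives
\begin{equation}\label{eq:frozen}
 \|u\|_X\lesssim\|\A^0u\|_Z+\|\BB^0u\|_{\mathcal Z}+\|u\|_{W^{k-1,p}},\qquad u\in\mathscr D .
\end{equation}
Now use the chart $x\mapsto\kappa(\lambda x)$ with $\lambda$ small. In this
chart, on $\mathscr D$,
\[
 \lambda^k\A=\A^0+\sum_{|\alpha|\le k}a_\alpha D^\alpha,\qquad
 \lambda^\ell\BB_\ell=\BB_\ell^0+\sum_{|\alpha|\le\ell}b_{\ell\alpha}D^\alpha|_{t=0}.
\]
After multiplication by a fixed cutoff equal to $1$ on the unit ball, the
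coefficients $a_\alpha$ and $b_{\ell\alpha}$ are $O(\lambda)$ in $C^k$. Use
Lemma~\ref{lem:norms}(ii)--(iv) for $\A$ and $\BB_{k-1}$, and (F2), (F3) for
$\BB_\ell$ with $\ell\le k-2$. We obtain
\[
 \|(\lambda^k\A-\A^0)u\|_Z+\big\|\big((\lambda^\ell\BB_\ell-\BB_\ell^0)u\big)_\ell\big\|_{\mathcal Z}
 \lesssim\lambda\|u\|_X .
\]
Fix $\lambda$ so small that this error is absorbed in \eqref{eq:frozen}. Then
\begin{equation}\label{eq:local}
 \|u\|_{\Bes^{k-\sigma}_{p,1}(\Omega)}\lesssim
 \|\A u\|_{L^1(\Omega)}+\|\BB u\|_{\T(\partial\Omega)}+\|u\|_{W^{k-1,p}(\Omega)}
\end{equation}
for all smooth $u$ supported in a fixed neighbourhood of $x_0$. The same holds
near an interior point. There we use Corollary~\ref{cor:interior} with
$f_1=\lambda^k\A u$ and $f_2=-\sum a_\alpha D^\alpha u$. By (F3),
$\|f_2\|_{\Bes^{-\sigma}_{p,1}}\lesssim\lambda\|u\|_{\Bes^{k-\sigma}_{p,1}}$,
which is again absorbed.

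Cover $\overline\Omega$ by finitely many such neighbourhoods, and apply
\eqref{eq:local} to $\zeta u$ for each $\zeta$ in a subordinate partition of
unity. The commutator of $\A$ with $\zeta$ has order at most $k-1$, so it maps
$W^{k-1,p}(\Omega)$ to $L^1(\Omega)$. The commutator of $\BB_\ell$ with $\zeta$
has order at most $\ell-1$. By (F2) it maps $W^{k-1,p}(\Omega)$ to
$\Bes^{k-\ell-1/p}_{p,p}(\partial\Omega)$. This space embeds in
$\Bes^{k-1-\ell}_{1,1}(\partial\Omega)$, because $p>1$ and $\partial\Omega$ is
compact. So \eqref{eq:local} holds for all $u\in C^\infty(\overline\Omega;V)$.

Since $\sigma<1$, the embedding
$\Bes^{k-\sigma}_{p,1}(\Omega)\subset W^{k-1,p}(\Omega)$ is compact. Hence
$\|u\|_{W^{k-1,p}}\le\eps\|u\|_{\Bes^{k-\sigma}_{p,1}}+C_\eps\|u\|_1$, and the
last term of \eqref{eq:local} may be replaced by $\|u\|_{L^1(\Omega)}$. As
$p\in(1,n')$ was arbitrary, (F1) gives (c). The case $p=n'$ of (c) and (F1) give
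(b).

\section{Necessity}

We now prove that (b) implies (a) in Theorem~\ref{thm:domain}, and the remaining
assertions of Theorem~\ref{thm:half}.

\subsection{Reductions}
Assume (b), and let $x_0\in\partial\Omega$ and $\kappa$ be as in
Section~\ref{sec:suff}. For $u\in C_c^\infty(\overline H;V)$, test (b) with
$\lambda^{k-n}u(\kappa^{-1}(\cdot)/\lambda)$. In the chart $\kappa$, the images
of this function under $\A$ and $\BB_\ell$ are
$\lambda^{-n}f_\lambda(\cdot/\lambda)$ and
$\lambda^{k-n-\ell}g_{\ell,\lambda}(\cdot/\lambda)$. Here $f_\lambda\to\A^0u$ and
$g_{\ell,\lambda}\to\BB^0_\ell u$ in $C_c^\infty$ as $\lambda\to0$. By (F4), and
after dropping the superscript $0$, we obtain
\begin{equation}\label{eq:blowup}
 \|D^{k-1}u\|_{L^{n'}(H)}\lesssim\|\A u\|_{L^1(H)}+\|\BB u\|_{\T(\R^d)} .
\end{equation}
By density this holds for all $u\in\Sch(\overline H;V)$. At an interior point
$x$, the same scaling gives \eqref{eq:VS} for $\A^x$.

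Each of \eqref{eq:blowup} and \eqref{eq:half} implies \eqref{eq:VS}, since a test
function can be translated into $H$. By Van Schaftingen's theorem, (E) and (C)
are therefore necessary in both theorems. From now on we assume
\eqref{eq:blowup} in Case 1 and \eqref{eq:half} in Case 2.

In Case 2 we need a larger class of test functions. Write
$\BB u=\mathsf P(D_y)g$, where $g=(D_t^\ell u(\cdot,0))_{\ell<k}$ and $\mathsf P$
is a polynomial matrix. Put
$\mathcal Lg=\theta(t)\sum_{\ell<k}(it)^\ell g_\ell/\ell!$.

\begin{lemma}\label{lem:approx}
If \eqref{eq:half} holds, then it holds for every $u\in\Sch(\overline H;V)$ with
$\BB u=0$ whose Cauchy data $g$ have compactly supported Fourier transform.
\end{lemma}

\begin{proof}
Let $\mathsf S$ be a polynomial matrix whose columns generate the module of
polynomial solutions $q$ of $\mathsf Pq=0$. The ring of smooth germs at a point
of $\R^d$ is flat over the ring of analytic germs, which is flat over the
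polynomials \cite[Chapter VI, Corollary 1.12, and Chapter III, \S4]{Mal}. So
every smooth solution of $\mathsf P\hat g=0$ is locally $\mathsf S$ times a
smooth function. By a partition of unity, $\hat g=\mathsf S\hat\varphi$ with
$\hat\varphi\in C_c^\infty$. The functions
\[
 u_N=\chi(x/N)(u-\mathcal Lg)+\mathcal L\,\mathsf S(D_y)\big(\chi(y/N)\varphi\big)
\]
lie in $C_c^\infty(\overline H;V)$. The first summand has zero Cauchy data and
$\mathsf P\mathsf S=0$, so $\BB u_N=0$. Finally $u_N\to u$ in
$\Sch(\overline H)$.
\end{proof}

\subsection{Necessity of (LS)}
In Case 2 we assume here the rank hypothesis of Theorem~\ref{thm:half}(ii).
Suppose that $0\ne\phi\in\M(\eta_0)$ and $\bs(\eta_0)\phi=0$ for some
$\eta_0\ne0$. We embed $\phi$ in a smooth family $\phi_\eta\in\Sch$ with
$\phi_{\eta_0}=\phi$. In Case 1 take $\phi_\eta=\phi$. In Case 2, the orthogonal
projection $\pi(\eta)$ onto $\ker\mathsf P(\eta)$ is smooth for $\eta\ne0$. We
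take
\[
 \phi_\eta=\phi+\mathcal L\big((\pi(\eta)-I)g^0\big),\qquad
 g^0=(D_t^\ell\phi(0))_{\ell<k},
\]
so that $\bs(\eta)\phi_\eta=0$.

Fix $a\in\Sch(\R^d)$ with $0\ne\hat a\in C_c^\infty$. For small $s>0$ define
$u_s$ by its Fourier transform in $y$:
\[
 \hat u_s(\eta,t)=s^{-d}\,\hat a\big((\eta-\eta_0)/s\big)\,\phi_\eta(t).
\]
For every constant coefficient operator $P$, Taylor's formula at $\eta_0$ gives
\[
 P(D)u_s(y,t)=e^{i\eta_0\cdot y}\big(a(sy)\,P(\eta_0,D_t)\phi(t)+s\,r_s(sy,t)\big),
\]
with $r_s$ bounded in $\Sch(\overline H)$. Since $D_t^{k-1}\phi\ne0$, it follows
that
\[
 \|D^{k-1}u_s\|_{L^{n'}(H)}\gtrsim s^{-d/n'},\qquad
 \|\A u_s\|_{L^1(H)}+\|\BB u_s\|_{W^{k,1}(\R^d)}\lesssim s^{1-d}.
\]
In Case 1 the last norm dominates $\|\BB u_s\|_\T$. In Case 2 we have
$\BB u_s=0$, and Lemma~\ref{lem:approx} applies. Since $d/n'=d^2/(d+1)>d-1$,
letting $s\to0$ gives a contradiction in both cases.

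\subsection{Necessity of boundary cancellation}
We may now assume (E) and (LS), and we make no rank hypothesis. Suppose that
some $e\ne0$ lies in the set in \eqref{eq:BC}. By \eqref{eq:Theta}, the symbol
$z(\eta)=\Theta(\eta)^\dagger\tilde\beta(\eta)e$ satisfies
\[
 z(\eta)\in\mathcal C(\eta),\qquad\mathcal B(\eta)z(\eta)=\beta(\eta)e .
\]
In particular $z\not\equiv0$. By Lemma~\ref{lem:ode}(i), the function
\[
 \phi_\eta(t)=|\eta|^{1-k}\,\Phi(\eta/|\eta|,t|\eta|)\,z(\eta)
\]
belongs to $\M(\eta)$, and $\gamma_\eta\phi_\eta=z(\eta)$. Define
$\varphi_N\in\Sch(\R^d)$ and $u_N\in\Sch(\overline H;V)$ by
\[
 \hat\varphi_N(\eta)=\chi(\eta/N)-\chi(N\eta),\qquad
 \hat u_N(\eta,t)=\hat\varphi_N(\eta)\phi_\eta(t).
\]
Then $\sup_N\|\varphi_N\|_1<\infty$ and $\A u_N=0$. We claim that
\begin{equation}\label{eq:bounded}
 \sup_N\|D^{k-1}u_N\|_{L^{n'}(H)}<\infty .
\end{equation}
In Case 1, $\BB u_N=(0,\dots,0,\varphi_Ne)$, and the claim follows from
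\eqref{eq:blowup}. In Case 2, $\mathcal B(\eta)(z(\eta)-\iota e)=0$, so
$\BB\big(u_N-\mathcal G_\eps(\varphi_Ne)\big)=0$. We apply Lemma~\ref{lem:approx}
to this function and let $\eps\to0$. The claim then follows from
\eqref{eq:lift3}.

We have $|D_t^{k-1}\phi_\eta(t)|\lesssim e^{-ct|\eta|}$. So $D_t^{k-1}u_N$
converges pointwise in $H$ to
\[
 \mathcal K(y,t)=(2\pi)^{-d}\int e^{iy\cdot\eta}\,D_t^{k-1}\phi_\eta(t)\,d\eta .
\]
This function is continuous and homogeneous of degree $1-n$. It is not
identically zero, because a nonzero decaying function $\phi_\eta$ has
$D_t^{k-1}\phi_\eta\ne0$. Hence $\int_H|\mathcal K|^{n'}=\infty$. By Fatou's
lemma this contradicts \eqref{eq:bounded}.

This completes the proof of Theorem~\ref{thm:half}, and of the equivalence of
(a), (b) and (c) in Theorem~\ref{thm:domain}.

\subsection{Homogeneous boundary conditions on a domain}
Clearly (b) implies (d). Suppose that $\BB$ is normal and that (d) holds. Use
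collar coordinates near $\partial\Omega$, with $t$ the distance to the boundary.
If $w$ has Cauchy data $g_\ell=D_t^\ell w|_{t=0}$, then
\[
 \BB_\ell w=\BB_\ell^x(\nu)g_\ell+\sum_{l<\ell}T_{\ell l}\,g_l,
\]
where $T_{\ell l}$ is a differential operator on $\partial\Omega$ of order at
most $\ell-l$. The maps $\BB_\ell^x(\nu)$ have smooth right inverses. Given
$u\in C^\infty(\overline\Omega;V)$, we can therefore solve recursively for smooth
$g_0,\dots,g_{k-1}$ such that the right sides equal $\BB_\ell u$ and
$\|g\|_\T\lesssim\|\BB u\|_\T$.

Split $g$ by a partition of unity on $\partial\Omega$. In each chart, lift the
corresponding piece by $\mathcal P(g_0,\dots,g_{k-2},0)+\mathcal G_\eps g_{k-1}$
with $\eps$ small. Multiply this lifting by a cutoff equal to $1$ near the
support of the piece. By \eqref{eq:lift2} and \eqref{eq:lift3}, the sum
$w\in C^\infty(\overline\Omega;V)$ of these functions satisfies
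\[
 \BB w=\BB u,\qquad\|w\|_{W^{k,1}(\Omega)}\lesssim\|\BB u\|_\T .
\]
Apply (d) to $u-w$, and the embedding $W^{k,1}\subset W^{k-1,n'}$ to $w$. This
gives (b), and Theorem~\ref{thm:domain} is proved.\qed

\section{Examples and proof of Corollary~\ref{cor:conj}}\label{sec:ex}

\subsection*{No boundary conditions}
Let $\A$ be homogeneous with constant coefficients, and let all $E_\ell=0$. Then
(BC) is void, and (LS) says that $\M_x(\eta)=0$. Under (E), the space
$\M_x(\eta)$ is finite dimensional and invariant under $D_t$. So it is nonzero
exactly when $\A(\eta+\tau\nu)$ has a kernel for some $\tau$ with
$\operatorname{Im}\tau>0$. Every unit vector is the inner normal at some point of
$\partial\Omega$. Hence (E) together with (LS) on all of $\partial\Omega$ is
$\CC$-ellipticity. This in turn implies (C), by \cite[Lemma 3.2]{GR}. So
Theorem~\ref{thm:domain} reduces to the characterization of \eqref{eq:GR} in
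\cite{GR}.

\subsection*{Boundary operators of order at most $k-2$}
If $E_{k-1}=0$, then (BC) is void. So (E), (C) and (LS) imply (b), and hence
(d). This is the positive part of Corollary~\ref{cor:conj}.

\subsection*{A counterexample in every dimension}
Let $V=\CC$, $\A=\nabla\Delta$ and $k=3$. Impose the single condition
$\BB_2u=\sum_{a,b}\nu_a\nu_b\,\partial_a\partial_bu=0$, which is normal. The
operator $\A$ is elliptic. It is canceling because $\A(\xi)V=\CC\xi$. We have
\[
 \M_x(\eta)=\CC e^{-|\eta|t},\qquad\bs_x(\eta)e^{-|\eta|t}=(0,0,|\eta|^2).
\]
So (LS) holds and (BC) fails. By Theorem~\ref{thm:domain}, (d) fails.

\subsection*{A first order operator with both behaviours}
Let $n\ge3$, let $V$ be the space of trace-free symmetric $n\times n$ matrices,
and let $\A$ be the row-wise curl:
\[
 (\A u)_{abc}=D_au_{bc}-D_bu_{ac}.
\]
If $\A(\xi)v=0$ with $\xi\in\R^n\setminus\{0\}$, then $v$ is a trace-free
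multiple of $\xi\otimes\xi$, so $v=0$. Thus (E) holds. Given $a,b$, let $\xi$ be
a coordinate vector with index outside $\{a,b\}$. Every $w\in\A(\xi)V$ then has
$w_{abc}=0$ for all $c$. Thus (C) holds.

To find $\M_x(\eta)$, rotate coordinates so that $\nu=e_n$ and $\eta=|\eta|e_1$.
If $u=e^{i\eta\cdot y}\phi(t)$ solves $\A u=0$, then
$|\eta|^2u_{bc}=D_bD_cu_{11}$. Taking the trace shows that $u_{11}$ is harmonic.
Conversely, Hessians of harmonic functions solve $\A u=0$. Therefore
\[
 \M_x(\eta)=\CC\,e^{-|\eta|t}\,\zeta\otimes\zeta,\qquad\zeta=\eta+i|\eta|\nu,\qquad
 (\zeta\otimes\zeta)\nu=i|\eta|\,\eta-|\eta|^2\nu .
\]
Consider the two boundary operators
\[
 \BB'u=\nu\cdot u\nu\in\CC,\qquad
 \BB''u=u\nu-(\nu\cdot u\nu)\nu\in T_x\partial\Omega\otimes\CC .
\]
Both are normal, and both satisfy (LS).

For $\BB'$, the image of $\M_x(\eta)$ is $\CC$ for every $\eta$. So (BC) fails,
and \eqref{eq:GR} is false under the condition $\nu\cdot u\nu=0$. This completes
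the proof of Corollary~\ref{cor:conj}.

For $\BB''$, the image is $\CC\eta$. These lines have trivial intersection
because $n\ge3$, so (BC) holds. Although $\A$ is not $\CC$-elliptic,
Theorem~\ref{thm:domain} gives
\[
 \|u\|_{L^{n',1}(\Omega)}\lesssim
 \|\A u\|_{L^1(\Omega)}+\|\BB''u\|_{L^1(\partial\Omega)}+\|u\|_{L^1(\Omega)} .
\]

\begin{thebibliography}{99}
\bibitem{BB} J. Bourgain and H. Brezis, \emph{New estimates for elliptic
equations and Hodge type systems}, J. Eur. Math. Soc. \textbf{9} (2007),
277--315.
\bibitem{BM} P. Bousquet and P. Mironescu, \emph{An elementary proof of an
inequality of Maz'ya involving $L^1$ vector fields}, in: Nonlinear Elliptic
Partial Differential Equations, Contemp. Math. \textbf{540}, Amer. Math. Soc.,
2011.
\bibitem{BVS} H. Brezis and J. Van Schaftingen, \emph{Boundary estimates for
elliptic systems with $L^1$-data}, Calc. Var. Partial Differential Equations
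\textbf{30} (2007), 369--388.
\bibitem{GR} F. Gmeineder and B. Rai\c t\u a, \emph{Embeddings for $\A$-weakly
differentiable functions on domains}, J. Funct. Anal. \textbf{277} (2019),
108278.
\bibitem{GRVS} F. Gmeineder, B. Rai\c t\u a and J. Van Schaftingen,
\emph{Boundary ellipticity and limiting $L^1$-estimates on halfspaces}, Adv.
Math. \textbf{439} (2024), 109490.
\bibitem{GHS} J. Goodman, F. Hern\'andez and D. Spector, \emph{Potential
estimates and Hodge systems with $L^1$ data on compact manifolds},
arXiv:2606.12891.
\bibitem{HP} J. Hounie and T. Picon, \emph{Fractional Hardy--Sobolev
inequalities for canceling elliptic differential operators}, arXiv:1809.08485.
\bibitem{LZ} Z. Long and W. Zou, \emph{Critical nonlinear potential
inequalities: path testing and anisotropic cancellation}, arXiv:2611.41381.
\bibitem{Mal} B. Malgrange, \emph{Ideals of Differentiable Functions}, Oxford
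University Press, 1966.
\bibitem{Orn} D. Ornstein, \emph{A non-inequality for differential operators in
the $L_1$ norm}, Arch. Rational Mech. Anal. \textbf{11} (1962), 40--49.
\bibitem{St1} D. Stolyarov, \emph{Hardy--Littlewood--Sobolev inequality for
$p=1$}, Sb. Math. \textbf{213} (2022); arXiv:2010.05297.
\bibitem{St2} D. Stolyarov, \emph{Fractional integration of summable functions:
Maz'ya's $\Phi$-inequalities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (2024).
\bibitem{St3} D. Stolyarov, \emph{Anisotropic Bourgain--Brezis inequalities},
arXiv:2608.21135.
\bibitem{Tr} H. Triebel, \emph{Theory of Function Spaces}, Birkh\"auser, 1983.
\bibitem{VS13} J. Van Schaftingen, \emph{Limiting Sobolev inequalities for
vector fields and canceling linear differential operators}, J. Eur. Math. Soc.
\textbf{15} (2013), 877--921.
\bibitem{VS14} J. Van Schaftingen, \emph{Limiting Bourgain--Brezis estimates for
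systems of linear differential equations: theme and variations}, J. Fixed Point
Theory Appl. \textbf{15} (2014), 273--297; arXiv:1311.6624.
\end{thebibliography}

\end{document}
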